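\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\B{\mathbb B}
\newcommand\I{\mathrm i}
\newcommand\hull{\operatorname{hull}}
\newcommand\Hess{\operatorname{Hess}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\begin{center}
{\bf\LARGE Every convex domain of $\C^n$ embeds properly into $\C^{n+1}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract.}
We show that every convex domain $D\subset\C^n$, $n\ge2$, is biholomorphic to a closed complex hypersurface of $\C^{n+1}$. This determines the embedding dimension of the ball, of the polydisc, and of all bounded symmetric domains. In fact, $D$ is exactly a hyperplane section of a Fatou--Bieberbach domain in $\C^{n+1}$. The main step is to push a compact subanalytic set of real codimension at least three towards infinity by automorphisms, with no assumption on its polynomial hull.

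\smallskip
\noindent{\bf Keywords.} Proper holomorphic embedding, Fatou--Bieberbach domain, exposed point.

\smallskip
\noindent{\bf MSC (2020):} 32Q40, 32H02, 32M17, 32E20.}
\end{quote}

\section{Introduction and main results}

The unit disc is biholomorphic to a closed complex curve in $\C^2$; the classical proof intersects a Fatou--Bieberbach domain with a line and applies the Riemann mapping theorem (see Stehl\'e \cite{St}). In dimension $n\ge2$, Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sch} proved that every Stein manifold embeds properly into $\C^{[3n/2]+1}$. This bound is optimal for the class of all Stein manifolds, but one expects much less room to be needed for the simplest ones. Globevnik \cite{G1} found arbitrarily small perturbations of the polydisc in $\C^n$ which embed properly into $\C^{n+1}$. There being no Riemann mapping theorem in several variables, this leaves open whether the polydisc itself, or the ball, does. To our knowledge, the question has been open for every $n\ge2$, and $[3n/2]+1$ is the best available bound for both domains.

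We answer the question affirmatively, in all dimensions and for all convex domains.

\begin{theorem}\label{th:embed}
Every convex domain $D\subset\C^n$ $(n\ge2)$ admits a proper holomorphic embedding into $\C^{n+1}$.
\end{theorem}

The domain need not be bounded or smooth. The theorem applies to every bounded symmetric domain, since its Harish-Chandra realization is convex. For bounded $D$ the dimension $n+1$ is optimal, by Liouville's theorem.

Recall that a \emph{Fatou--Bieberbach domain} is a domain $\Omega\subset\C^m$ biholomorphic to $\C^m$; for convenience we allow $\Omega=\C^m$. Write the points of $\C^{n+1}$ as $(z,t)\in\C^n\times\C$, and identify $\C^n$ with the hyperplane $\Pi=\{t=0\}$. Theorem \ref{th:embed} comes from the following more precise result.

\begin{theorem}\label{th:section}
Let $D\subset\C^n$ $(n\ge2)$ be a convex domain and $L\subset\C^{n+1}$ be a polynomially convex compact set with $L\cap\Pi\subset D$. Then there is an injective holomorphic map $\Psi\colon\C^{n+1}\to\C^{n+1}$, as close to the identity on $L$ as desired, whose image $\Omega$ satisfies
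\[
L\subset\Omega\quad\text{and}\quad\Omega\cap\Pi=D.
\]
\end{theorem}

Indeed, $D$ is then a closed submanifold of $\Omega$, so $\Psi^{-1}|_D$ is a proper embedding.

The study of linear sections of Fatou--Bieberbach domains goes back to Rosay and Rudin \cite{RR}. In $\C^2$, Globevnik \cite{G2} obtained line sections having a component close to a round disc, and Wold \cite{W2} obtained one having the unit disc as a component. Theorem \ref{th:section} prescribes the whole section.

The difficulty is to keep the boundary of $D$ out of $\Omega$. Anders\'en--Lempert theory moves a compact set far away, while almost fixing another one, when their union is polynomially convex. The boundary of a ball in $\Pi$ is very far from this situation, since its hull is the whole ball. We show that a bound on the dimension can replace polynomial convexity.

\begin{theorem}\label{th:avoid}
Let $\Sigma\subset\C^m$ $(m\ge2)$ be a compact subanalytic set of real dimension at most $2m-3$. Every compact convex set $K\subset\C^m\setminus\Sigma$ is contained in a Fatou--Bieberbach domain disjoint from $\Sigma$.
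\end{theorem}

For $m=2$ the set $\Sigma$ is a real curve. That case is close to the work of Wold \cite{W1,W2} and of Forstneri\v c and Wold \cite{FW}, who open up a closed boundary curve by sending one of its points to infinity. In higher dimensions, removing a point does not destroy the hull of a sphere, by the Hartogs phenomenon.

The proofs are given in Section \ref{sec:proofs}. They share some tools with the construction of complete dense minimal surfaces by Alarc\'on and Castro-Infantes \cite{AC}. There, the desired behaviour is prescribed on attached arcs and realized by Mergelyan approximation, and boundary points are exposed as in \cite{FW}, so that a recursion can be run without changing the complex structure. We apply similar tools to the ambient space. Exposing points, in the form due to Diederich, Forn\ae ss, and Wold \cite{DFW}, reduces the problem to pushing $\Sigma$ out of a convex cap. We slice the cap by parallel hyperplanes and use induction on the dimension. The solutions for different slices need not be compatible. We join them across attached arcs, along which the slices are shrunk almost to points, so that general position applies.

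We also use Anders\'en--Lempert theory \cite{AL,FR}, Varolin's version of it for a hyperplane \cite{V}, and Eliashberg's method of surrounding a stable disc by pseudoconvex hypersurfaces \cite{E,CE}. Some consequences are collected in Section \ref{sec:further}.

\section{Preliminaries}

Automorphisms are holomorphic, and approximation is uniform. We write $bX$ for the boundary of $X$. The polynomial hull of a compact set $X\subset\C^m$ is denoted by $\hull(X)$. The following facts are standard \cite{Sto}.

\begin{enumerate}[\rm (H1)]
\item A polynomially convex compact set has a basis of polynomially convex compact neighborhoods, and a basis of Stein open neighborhoods. Hence, if $\hull(X)$ lies in an open set $O$, so does the hull of every compact set lying close enough to $X$.
\item If a disjoint union $K_1\cup K_2$ of compact sets is polynomially convex and $X_i\subset K_i$ are compact, then $\hull(X_1\cup X_2)=\hull(X_1)\cup\hull(X_2)$ and $\hull(X_i)\subset K_i$. Two polynomially convex compact sets on which the real part of a polynomial has opposite signs have polynomially convex union.
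\item (Rossi's local maximum principle.) If $N$ is relatively open in $\hull(X)$ and $\overline N\cap X=\emptyset$, then $N$ lies in the hull of its relative boundary in $\hull(X)$.
\end{enumerate}

The next lemma is also well known.

\begin{lemma}\label{lem:ext}
Let $K\subset\C^{n+1}$ be compact and polynomially convex.
\begin{enumerate}[\rm (a)]
\item If $f(z)$ is a polynomial with $|f|<1$ on $K\cap\Pi$, then there are polynomials $F_N=f^N+t^2G_N(z,t)$ which tend to $0$ on $K$ as $N\to\infty$.
\item If $S\subset\Pi$ is compact, then $\hull(K\cup S)=K\cup\hull(S\cup(K\cap\Pi))\subset K\cup\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Stein neighborhood $U$ of $K$ with $|f|<1$ on $U\cap\Pi$. The map $F\mapsto(F,\partial_tF)|_\Pi$ from $\mathcal O(U)$ to $\mathcal O(U\cap\Pi)^2$ is surjective by Cartan's Theorem B, hence open. So $(f^N,0)$ has preimages $\widetilde F_N$ tending to $0$. Approximating $(\widetilde F_N-f^N)/t^2$ on $K$ by polynomials proves (a).

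A point outside $K\cup\Pi$ is separated from $K\cup S$ by $tp^N$, where the polynomial $p$ separates it from $K$. A point of $\Pi$ outside $\hull(S\cup(K\cap\Pi))$ is separated from $K\cup S$ by a polynomial given by (a). This proves (b).
\end{proof}

\begin{theorem}[\cite{AL,FR,V}]\label{th:AL}
Let $K\subset\C^m$ $(m\ge2)$ be compact. Let $\varphi_\tau$, $0\le\tau\le1$, be a smooth isotopy of injective holomorphic maps from a neighborhood of $K$ to $\C^m$, such that $\varphi_0$ is the identity and every $\varphi_\tau(K)$ is polynomially convex. Then $\varphi_1$ can be approximated on a neighborhood of $K$ by automorphisms of $\C^m$. If $m=n+1\ge3$ and the velocity field of the isotopy is tangent to $\Pi$, the automorphisms can be chosen to map $\Pi$ onto $\Pi$.
\end{theorem}

The last assertion rests on the fact that polynomial vector fields tangent to $\Pi$ are Lie combinations of complete ones tangent to $\Pi$. We recall why. For the fields $t^jf(z)\partial_{z_k}$ this is the Anders\'en--Lempert theorem in $\C^n$, which needs $n\ge2$. The remaining ones come from
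\[
[\,t^j\partial_{z_1},\,tf(z)\partial_t\,]=t^{j+1}(\partial_{z_1}f)\,\partial_t-jt^jf\,\partial_{z_1}.
\]

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{DFW}}]\label{th:DFW}
Let $X\subset\C^m$ $(m\ge2)$ be the closure of a bounded strongly pseudoconvex domain with smooth boundary, and assume that $X$ is polynomially convex. For each $p\in bX$ there is an automorphism $\Theta$ of $\C^m$ such that $\Theta(p)=(1,0,\dots,0)$ and $\Theta(X\setminus\{p\})$ lies in the open unit ball.
\end{theorem}

We call $\Sigma\subset\C^m$ \emph{thin} if it is compact, subanalytic, and of real dimension at most $2m-3$. Automorphisms preserve thinness. We use the basic stratification, dimension, and finiteness properties of bounded subanalytic sets; see \cite{DM}.

A nonconstant complex affine function $x$ is \emph{admissible} for a thin set $\Sigma$ if all but finitely many fibres of $x|_\Sigma$ have dimension at most $2m-5$ (when $m\ge3$), or contain at most one point (when $m=2$).

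Admissible functions are dense. Indeed, if $m\ge3$, a generic $x$ has real rank $2$ somewhere on each connected analytic stratum of dimension $2m-3$. Hence $x|_\Sigma$ is a submersion off a subanalytic set of dimension at most $2m-4$, and only finitely many fibres of that set can have dimension $2m-4$. If $m=2$, the map sending two distinct points of $\Sigma$ to the direction in $\C\mathbb P^1$ of their difference is defined on a set of dimension at most $2$. Its generic fibre is therefore finite.

We end with a lemma in one variable.

\begin{lemma}\label{lem:plane}
Let $Y\subset\C$ be a compact set with connected complement, $\Gamma\subset\C$ be a compact subanalytic set of dimension at most $1$, and $R>0$. A polynomial $f$ with $|f|>R$ on $Y\cap\Gamma$ can be approximated on $Y$ by polynomials of modulus greater than $R$ on all of $\Gamma$.
\end{lemma}

\begin{proof}
Hilbert's lemniscate theorem gives a nonconstant polynomial $p$ and $\eta>0$ such that $|p|<1-\eta$ on $Y$ and $|p|>1+\eta$ on $\Gamma\cap\{|f|\le R\}$. Rescale $p$ slightly and decrease $\eta$. Then $\Gamma\cap\{1-\eta\le|p|\le1+\eta\}$ consists of finitely many disjoint smooth arcs $\gamma_i$, each mapped diffeomorphically onto $[1-\eta,1+\eta]$ by $|p|$. Let $x_i\in\gamma_i$ satisfy $|p(x_i)|=1$, and let $N\to\infty$ along a sequence such that $p(x_i)^N\to1$ for all $i$.

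There is $c>0$ such that, for all large $N$ in the sequence,
\[
|1+p^N|\ge c\max\{1,|p|^N\}\quad\text{on }\Gamma.
\]
Otherwise $p(y_N)^N\to-1$ along a subsequence, for some $y_N\in\Gamma$. Then $N\log|p(y_N)|\to0$, so we may assume that $y_N\in\gamma_i$ and $N|y_N-x_i|\to0$. This gives $p(y_N)^N\to1$, a contradiction.

The set $Y'=\{|p|\le1-\eta\}\cup\bigcup_i\gamma_i$ has connected complement. Multiply $f$ along the arcs by a suitable continuous function $\ge1$ and apply Mergelyan's theorem. We get a polynomial $f_1$, close to $f$ on $Y$, with $|f_1|>R$ on $\Gamma\cap Y'$ and $|f_1|>R/c$ on each $\gamma_i\cap\{|p|\ge1-\eta/2\}$. After adding a small constant, $f_1$ has no zeros on $\Gamma$. Then $f_1(1+p^N)$ is as required for large $N$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Theorems \ref{th:section} and \ref{th:avoid} are obtained by iterating the next two lemmas, respectively.

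\begin{lemma}\label{lem:main}
Let $D$ and $L$ be as in Theorem \ref{th:section}, and let $A\subset\C^{n+1}$ be compact. There are automorphisms $\Psi$ of $\C^{n+1}$, arbitrarily close to the identity on $L$, such that $\Psi(A)\cap\Pi\subset D$.
\end{lemma}

\begin{lemma}\label{lem:push}
Let $\rho$ be a smooth plurisubharmonic exhaustion function on $\C^m$ $(m\ge2)$ which is strongly plurisubharmonic and has no critical points on $\{\rho\ge0\}$. Let $L\subset\{\rho<0\}$ and $A\subset\C^m$ be compact, and let $\Sigma\subset\{\rho>0\}$ be thin. There are automorphisms $\Psi$ of $\C^m$, arbitrarily close to the identity on $L$, such that $\Psi(A)\cap\Sigma=\emptyset$.
\end{lemma}

In both lemmas $L$ may be replaced by a small compact neighborhood, so $\Psi^{-1}$ can also be taken close to the identity on $L$. We deduce the theorems first. Lemma \ref{lem:push} is proved in Subsection \ref{ss:push}, and Lemma \ref{lem:main} in Subsection \ref{ss:main}.

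\subsection{Proof of Theorem \ref{th:section} assuming Lemma \ref{lem:main}}

Exhaust $D$ by compact sets $\emptyset=C_1\subset C_2\subset\cdots$. We construct automorphisms $\Psi_k$ and increasing closed balls $\B_k$, centred at $0$ and of radius at least $k$, such that
\begin{enumerate}[\rm (a$_k$)]
\item $\Psi_k(\B_k)\cap\Pi\subset D$,
\item $L\cup C_k\subset\Psi_k(\mathring\B_k)$.
\end{enumerate}
Choose $\B_1$ with $L\subset\mathring\B_1$. Lemma \ref{lem:main} provides $\Psi_1$, close to the identity near $L$.

Given $\Psi_k$ and $\B_k$, take a compact convex set $C\subset D$ containing $C_{k+1}$ and $\Psi_k(\B_k)\cap\Pi$. By Lemma \ref{lem:ext}, the set $L_k=\Psi_k(\B_k)\cup C$ is polynomially convex. Choose $\B_{k+1}$ so large that $L_k\subset\Psi_k(\mathring\B_{k+1})$. Lemma \ref{lem:main} gives an automorphism $\Lambda$, close to the identity near $L_k$, with $\Lambda(\Psi_k(\B_{k+1}))\cap\Pi\subset D$. Then $\Psi_{k+1}=\Lambda\circ\Psi_k$ satisfies (a$_{k+1}$) and (b$_{k+1}$), and is as close to $\Psi_k$ on $\B_k$ as we wish.

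Conditions (a$_k$) and (b$_k$) hold for every holomorphic map close enough to $\Psi_k$ on $\B_k$, by compactness and Rouch\'e's theorem. If the approximations improve fast enough, $\Psi_k$ therefore converges to an entire map $\Psi$ which satisfies all these conditions, is close to the identity on $L$, and has nonzero Jacobian at $0$. A nondegenerate limit of injective holomorphic maps is injective. Conditions (a$_k$) give $\Omega\cap\Pi\subset D$, and conditions (b$_k$) give $L\cup D\subset\Omega$. \qed

\subsection{Proof of Theorem \ref{th:avoid} assuming Lemma \ref{lem:push}}

Take a strongly convex exhaustion function which is negative on $K$ and positive on $\Sigma$. Lemma \ref{lem:push} gives $\Psi_1$ and a ball $\B_1$ with $K\subset\Psi_1(\mathring\B_1)$ and $\Psi_1(\B_1)\cap\Sigma=\emptyset$. Given $\Psi_k$ with $\Psi_k(\B_k)\cap\Sigma=\emptyset$, apply the lemma in the same way to $L=\B_k$, a larger ball $A=\B_{k+1}$, and the thin set $\Psi_k^{-1}(\Sigma)$. If $\Lambda$ is the resulting automorphism, put $\Psi_{k+1}=\Psi_k\circ\Lambda$. Pass to the limit as above. \qed

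\subsection{Proof of Lemma \ref{lem:push}}\label{ss:push}

We prove the lemma together with the following two.

\begin{lemma}\label{lem:cap}
Let $A,L\subset\C^m$ $(m\ge2)$ be compact, and let $x$ be a nonconstant complex affine function. Assume that $A\cap\{\Re x\ge-1\}$ is convex and that $\Re x<0$ on $L$. Let $\Sigma$ be a thin set disjoint from $A\cap\{\Re x\le0\}$. Then there are automorphisms $\Psi$, arbitrarily close to the identity on $L$, with $\Psi(A)\cap\Sigma=\emptyset$. If $x$ is admissible for $\Sigma$, we can have $x\circ\Psi=x$.
\end{lemma}

In any dimension, let $\Delta$ be the open unit polydisc and $\|\cdot\|$ the maximum norm. Let $Z$ be the cylinder on which all coordinates except the first have modulus at most $4$.

\begin{lemma}\label{lem:cyl}
If a compact convex set $K\subset\C^m$ $(m\ge2)$ is disjoint from a thin set $\Sigma$, there is an automorphism $\Phi$ with $\Phi(K)\subset\Delta$ and $\Phi(\Sigma)\cap Z=\emptyset$.
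\end{lemma}

The proof is by induction on $m$. Steps 1 and 2 show that Lemma \ref{lem:cap} implies Lemmas \ref{lem:push} and \ref{lem:cyl} in the same dimension. Step 3 proves Lemma \ref{lem:cap} for $m=2$. Step 4 proves it for $m\ge3$, using Lemma \ref{lem:cyl} in dimension $m-1$.

\medskip
\noindent\emph{Step 1: Lemma \ref{lem:cap} implies Lemma \ref{lem:push}.}
For compact sets $X,X'$, write $X\to X'$ if, for every thin set $\Sigma$ disjoint from $X$, there are automorphisms $\Psi$ arbitrarily close to the identity on $L$ with $\Psi^{-1}(\Sigma)\cap X'=\emptyset$. This relation is transitive, and it holds when $X'\subset X$. Put $X_c=\{\rho\le c\}$. By compactness of intervals, it suffices to show that for each $c\ge0$ there is $\epsilon>0$ with $X_{c-\epsilon}\to X_{c+\epsilon}$.

The set $X_c$ is polynomially convex. It is connected, being a deformation retract of $\C^m$. Given $p\in bX_c$, use the automorphism $\Theta$ of Theorem \ref{th:DFW} as a coordinate system, and let $u$ be the real part of the first coordinate. In these coordinates $bX_c$ is strongly convex at $p$. Thus $e^{\lambda\rho}$ is strongly convex on a small closed ball around $p$, disjoint from $L$, if $\lambda$ is large. For small $\eta>0$, the set $X_c\cap\{u\ge1-3\eta\}$ lies in the interior of that ball. Consequently, $\{\tilde\rho\le c\}\cap\{u\ge1-3\eta\}$ is convex in these coordinates whenever $\tilde\rho-\rho$ is small in the $\mathcal C^2$ norm.

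Cover $bX_c$ by finitely many sets $\{u_j>1-\eta_j\}$, $j=1,\dots,r$, of this kind. Choose smooth functions $\chi_j\ge0$, compactly supported in these sets, whose sum is at most $1$ and equals $1$ near $bX_c$. For small $\epsilon>0$ put
\[
A_j=\{\rho+\epsilon-2\epsilon(\chi_1+\dots+\chi_j)\le c\}.
\]
Then $A_0=X_{c-\epsilon}$, $A_r=X_{c+\epsilon}$, and $A_j\cap\{u_j\le1-\eta_j\}\subset A_{j-1}$. Apply Lemma \ref{lem:cap} in the $j$-th coordinate system, with $\Re x=(u_j-1+\eta_j)/(2\eta_j)$. It gives $A_{j-1}\to A_j$, as required.

\medskip
\noindent\emph{Step 2: Lemmas \ref{lem:cap} and \ref{lem:push} imply Lemma \ref{lem:cyl}.}
We may replace $K$ and $\Sigma$ by their images under an automorphism. After a dilation, $K\subset\frac12\Delta$. By Lemma \ref{lem:push}, with a strongly convex $\rho$, we may also assume that $\Sigma\cap5\overline\Delta=\emptyset$. After a small linear change, the first coordinate $x$ is admissible.

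Now $\Sigma$ misses $Z\cap\{x\in Q\}$, where $Q=[-2,2]^2\subset\C$. Move the four sides of $Q$ outwards one at a time, until $Q\supset x(\Sigma)$. Each time, apply Lemma \ref{lem:cap} with $L=\overline\Delta$ and an affine function of $x$, and replace $K,\Sigma$ by $\Psi^{-1}(K),\Psi^{-1}(\Sigma)$. This changes neither $x(\Sigma)$ nor the admissibility of $x$. At the end, $K\subset\Delta$ and $\Sigma\cap Z=\emptyset$.

\medskip
\noindent\emph{Step 3: Lemma \ref{lem:cap} for $m=2$.}
We start with reductions valid for every $m$. If $x$ is not admissible, replace it by $2\tilde x$, where $\tilde x$ is admissible and close to $x$. We may also subtract a small positive constant from $x$, so that no exceptional fibre lies over the imaginary axis. These changes preserve the hypotheses.

Use affine coordinates $(x,w)\in\C\times\C^{m-1}$, and denote fibres by $A_x,\Sigma_x\subset\C^{m-1}$. By compactness, they depend upper semicontinuously on $x$. Choose a square $Q=[-\ell,\ell]^2\subset\C$ containing $x(A\cup L\cup\Sigma)$ in its interior, and put $Q_-=Q\cap\{\Re x\le0\}$.

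Let $m=2$. Choose the subtracted constant generically. For small $\eta>0$, the set $\Sigma\cap\{0\le\Re x\le\eta\}$ then consists of graphs $w=w_i(x)$ over finitely many disjoint arcs $\gamma_i$, each parametrized by $\Re x\in[0,\eta]$. At the initial point of $\gamma_i$, the point $w_i(x)$ is outside the convex set $A_x$. After decreasing $\eta$, there are therefore unit complex numbers $v_i$ with
\[
w_i(x)\notin A_x+[0,\infty)v_i\quad\text{for all }x\in\gamma_i.
\]
Take $R>2\max_{A\cup\Sigma}|w|$. Define $g=0$ on $Q_-$ and $g=2Rv_i\Re x/\eta$ on $\gamma_i$. By Mergelyan's theorem and Lemma \ref{lem:plane}, we can approximate $g$ on $Q_-\cup\bigcup_i\gamma_i$ by a polynomial $\tilde g$ with $|\tilde g|>R$ on $x(\Sigma)\cap\{\Re x\ge\eta\}$. The shear $\Psi(x,w)=(x,w+\tilde g(x))$ has the required properties.

\medskip
\noindent\emph{Step 4: Lemma \ref{lem:cap} for $m\ge3$.}
Keep the reductions and notation of Step 3. We shall arrange that, for $\Re x>0$, the image of $A_x$ is in one of three positions: inside a cylinder which misses $\Sigma_x$, very close to a point outside $\Sigma_x$, or far away.

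\smallskip
\emph{The cylinders.}
The set $\{y\in\mathbb R:A_{\I y}\ne\emptyset\}$ is a compact interval, possibly empty. For $y$ in it, $A_{\I y}$ is convex and $\Sigma_{\I y}$ is thin in $\C^{m-1}$, so Lemma \ref{lem:cyl} applies. Its conclusion persists for nearby fibres. Hence there are numbers $-\ell=y_0<\dots<y_k=\ell$, with $A_{\I y_i}\neq\emptyset$ for $0<i<k$, a small $\eta>0$, and automorphisms $\Phi_1,\dots,\Phi_k$ of $\C^{m-1}$ as follows. Setting $S_j=(0,\ell]\times(y_{j-1},y_j)\subset\C$, we have
\begin{equation}\label{eq:cyl}
\Phi_j(A_x)\subset\Delta,\quad\Phi_j(\Sigma_x)\cap Z=\emptyset
\qquad\text{if }x\in\overline S_j,\ \Re x\le\eta,\ A_x\ne\emptyset.
\end{equation}
For $0<i<k$, choose an open convex set $W_i$ with
\[
A_{\I y_i}\subset W_i\subset\Phi_i^{-1}(\Delta)\cap\Phi_{i+1}^{-1}(\Delta).
\]
Decrease $\eta$ so that $A_x\subset W_i$ for $x$ in the arc $\sigma_i=[0,\eta]\times\{y_i\}$. Choose $\omega>0$ such that $2\omega<y_j-y_{j-1}$ for all $j$, and $A_x=\emptyset$ when $|\Im x|\ge\ell-2\omega$. Put
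\[
N_i=Q\cap\big([\eta,\ell]\times[y_i-\omega,y_i+\omega]\big),\qquad 0\le i\le k.
\]
Fix $R>3$ with $\Phi_j(\Sigma_x)\subset(R-3)\Delta$ for all $j$ and $x$.

For $g,h\in\C$ define
\[
T_j^{g,h}(w)=\Phi_j^{-1}\big(\Phi_j(w)+(g,h,0,\dots,0)\big).
\]
Let $\epsilon>0$ be small. Fix a ball in $\C^{m-1}$ whose interior contains the projection of $A\cup L\cup\Sigma$ and all the sets $\Phi_j^{-1}(\overline\Delta)$. Choose $\delta\in(0,1)$ with this property:
\begin{itemize}
\item[$(*)$] Any composition of at most $k$ maps $T_l^{g,h}$ with $|g|,|h|<\delta$ moves the points of that ball by less than $\epsilon$, and by less than $1$ in each coordinate system $\Phi_j$.
\end{itemize}
Our automorphism will be
\begin{equation}\label{eq:Psi}
\Psi(x,w)=\big(x,\,T_x(\alpha_x(w))\big),\qquad
T_x=T_k^{g_k(x),h_k(x)}\circ\dots\circ T_1^{g_1(x),h_1(x)},
\end{equation}
where $\alpha_x(w)=e^{s(x)}w+b(x)$ and $s,b,g_j,h_j$ are polynomial maps.

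\smallskip
\emph{General position.}
By Runge's theorem there are polynomials $g_j^0$ with
\[
|g_j^0|<\delta\ \text{ on }Q\setminus S_j,\qquad
|g_j^0|>R\ \text{ on }[\eta,\ell]\times[y_{j-1}+\omega,y_j-\omega].
\]
Let $T_x^0$ be the map $T_x$ formed with $g_j=g_j^0$ and $h_j=0$. The compact set
\[
\{(T_x^0)^{-1}(w):(x,w)\in\Sigma\}\subset\C^{m-1}
\]
has dimension at most $2m-3$, so it is nowhere dense. For $0<i<k$, choose a closed ball $\beta_i\subset W_i$ disjoint from it. There is $\delta'\in(0,\delta)$ such that
\begin{equation}\label{eq:generic}
T_x(\beta_i)\cap\Sigma_x=\emptyset\quad\text{for }x\in N_i,
\end{equation}
whenever $|g_j-g_j^0|<\delta'$ and $|h_j|<\delta'$ on $N_i$ for all $j$.

\smallskip
\emph{Shrinking along the arcs.}
The set $Y=Q_-\cup\bigcup_{0<i<k}(\sigma_i\cup N_i)$ has connected complement. Define $\alpha_x$ for $x\in Y$ as follows. It is the identity on $Q_-$. Along $\sigma_i$ it is a homothety about the centre of $\beta_i$, with ratio decreasing from $1$ to a small positive number. On $N_i$ it is constant.

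Apply Mergelyan's theorem to $s$ and $b$. We obtain polynomial data such that $\alpha_x$ is close to the identity for $x\in Q_-$, and
\begin{equation}\label{eq:alpha}
\alpha_x(A_x)\subset W_i\ \ (x\in\sigma_i),\qquad
\alpha_x(A_x)\subset\beta_i\ \ (x\in N_i),\qquad 0<i<k.
\end{equation}
Measure distances in $\C=\mathbb R^2$ by the maximum norm. For a small $\theta$ with $0<2\theta<\min\{\eta,\omega\}$, we then have
\begin{equation}\label{eq:near}
\Phi_j(\alpha_x(A_x))\subset\Delta\qquad
\text{if }x\in\overline S_j\text{ and }\operatorname{dist}(x,Y)\le2\theta.
\end{equation}

\smallskip
\emph{Sending the other fibres far away.}
Consider the T-shaped polygon
\[
F_j=\big([\theta,\eta-\theta]\times[y_{j-1}+\theta,y_j-\theta]\big)\cup
\big([\theta,\ell]\times[y_{j-1}+\omega,y_j-\omega]\big)\subset S_j.
\]
The compact set $(Q\setminus S_j)\cup N_{j-1}\cup N_j$ has connected complement. It meets $bF_j$ only in two horizontal segments, where $|g_j^0|>R$. Lemma \ref{lem:plane} gives a polynomial $g_j$ with
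\[
|g_j|<\delta\ \text{ on }Q\setminus S_j,\qquad
|g_j-g_j^0|<\delta'\ \text{ on every }N_i,\qquad
|g_j|>R\ \text{ on }bF_j.
\]
Put $F_j'=\{x\in F_j:\operatorname{dist}(x,Q\setminus F_j)\ge\theta'\}$, with $\theta'\in(0,\theta)$ so small that $|g_j|>R$ on $F_j\setminus F_j'$.

The compact sets $\overline{Q\setminus F_j}$ and $F_j'$ are disjoint. Their union has connected complement, because the gap between them reaches the right side of $Q$. Use Runge's theorem to choose $h_1,\dots,h_k$, in this order. We require that $|h_j|<\delta'$ on $\overline{Q\setminus F_j}$, a set which contains every $N_i$. On $F_j'$ we take $h_j$ so large that
\begin{equation}\label{eq:far}
\|u_j(x,a)+(g_j(x),h_j(x),0,\dots,0)\|>R\qquad(x\in F_j',\ a\in A_x),
\end{equation}
where
\[
u_j(x,a)=\Phi_j\circ T_{j-1}^{g_{j-1}(x),h_{j-1}(x)}\circ\dots\circ T_1^{g_1(x),h_1(x)}\circ\alpha_x(a).
\]
This is possible since $u_j$ does not involve $h_j,\dots,h_k$.

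\smallskip
\emph{Verification.}
By $(*)$, the map \eqref{eq:Psi} is close to the identity on $(A\cup L)\cap\{\Re x\le0\}$. For small $\epsilon$, the image of $A\cap\{\Re x\le0\}$ thus misses $\Sigma$.

Suppose that $w=T_x(\alpha_x(a))\in\Sigma_x$ for some $x\in\overline S_j$ and $a\in A_x$. By \eqref{eq:generic} and \eqref{eq:alpha}, $x$ lies in no $N_i$; recall that $A$ has no points over $N_0\cup N_k$. For $l\ne j$ we have $|g_l(x)|,|h_l(x)|<\delta$. Applying $(*)$ to the inverses of the factors with $l>j$ gives
\begin{equation}\label{eq:hit}
\|u_j(x,a)+(g_j(x),h_j(x),0,\dots,0)-\Phi_j(w)\|<1.
\end{equation}
Since $\|\Phi_j(w)\|<R-3$, \eqref{eq:far} shows that $x\notin F_j'$. As $A_x\neq\emptyset$, it follows that $\operatorname{dist}(x,Y)\le2\theta$. So $\|u_j(x,a)\|<2$, by \eqref{eq:near} and $(*)$.

Now \eqref{eq:hit} gives $|g_j(x)|<R$, and hence $x\notin F_j$. Therefore $\Re x<\eta$ and $|h_j(x)|<1$. Using \eqref{eq:hit} once more, we get $\Phi_j(w)\in Z$, contrary to \eqref{eq:cyl}. This closes the induction, and proves Lemmas \ref{lem:push}, \ref{lem:cap}, and \ref{lem:cyl}. \qed

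\subsection{Proof of Lemma \ref{lem:main}}\label{ss:main}

We may assume that $A$ is a closed ball. We also replace $L$ by a small polynomially convex neighborhood. Inverses and compositions of maps close to the identity on the new $L$ are then close to the identity on the original one.

Since $D$ is convex, there are finitely many complex affine functions $\lambda_j$ on $\C^n$ such that the convex set
\[
P=\{z:|\lambda_j(z)|<1\text{ for all }j\}
\]
is nonempty and satisfies $L\cap\Pi\subset P\Subset D$. After a translation, $0\in P$. The boundary $\Sigma$ of $P$ in $\Pi$ has dimension $2n-1$, so it is thin in $\C^{n+1}$.

We first move $A$ off $\Sigma$. We then separate the part of its section lying outside $P$ from the rest, in the sense of polynomial convexity. Finally we move that part into $P$.

\medskip
\noindent\emph{Step 1: Moving $A$ off $\Sigma$.}
We need a function $\rho$ as in Lemma \ref{lem:push}. Call a smooth plurisubharmonic exhaustion function $\rho$ on $\C^{n+1}$ \emph{adapted} if $\rho<0$ on $L$, $\rho>0$ on $\Sigma$, and the following hold on a neighborhood of $\{\rho\ge0\}$:
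\begin{itemize}
\item $\rho$ is strongly plurisubharmonic;
\item $\partial\rho/\partial t=0$ along $\Pi$;
\item $\rho$ has finitely many critical points, all nondegenerate and lying in $\{\rho>0\}\setminus\Pi$.
\end{itemize}

Adapted functions exist. For large $N$, Lemma \ref{lem:ext} gives polynomials $F_j=\lambda_j^N+t^2G_j$ which are small on $L$ and at $0$. Consider
\[
\rho=\sum_j|F_j|^2+\epsilon(|z|^2+|t|^2)-c,
\]
with $\epsilon>0$ small and $c\in(\frac12,1)$ chosen so that $0$ is a regular value. The function $\rho|_\Pi$ is convex and negative at $0$, so $\rho$ has no critical points on $\Pi\cap\{\rho\ge0\}$. A real polynomial has finitely many critical values, so the critical set of $\rho$ is compact. A small perturbation supported in $\{\rho>0\}\setminus\Pi$ makes $\rho$ adapted.

We now show that the number of critical points in $\{\rho>0\}$ can be reduced by one. This is a form of Eliashberg's surrounding construction \cite{E,CE}. We include a proof because we need it to leave a neighborhood of $\Pi$ untouched.

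Let $J$ be the complex structure and $\mathcal Lu(v)=-d(du\circ J)(v,Jv)$ the Levi form. Near $\{\rho\ge0\}$ use the K\"ahler metric $|v|^2=\mathcal L\rho(v)$. Then
\[
\mathcal Lu(v)=\Hess u(v,v)+\Hess u(Jv,Jv).
\]
The gradient $\xi$ of $\rho$ is tangent to $\Pi$, because $\rho_t$ and all $\rho_{t\bar z_j}$ vanish there.

Let $q$ be a critical point with the least positive critical value. For small $\epsilon>0$, the stable manifold $M$ of $q$ for $\xi$ is a closed submanifold of $\{\rho>-2\epsilon\}$. It is bounded and disjoint from $\Pi$. The flow of $\xi$ multiplies the K\"ahler form by $e^\tau$ in time $\tau$, while vectors tangent to $M$ tend to $0$ under it. So the K\"ahler form vanishes on $M$; that is, $J(TM)\perp TM$.

Let $r$ be the distance to $M$. We work in a thin tube $\{r\le\sigma,\ \rho\ge-\epsilon\}$ which misses $\Pi$ and the other critical points. Let $f\ge0$ be a smooth function with compact support in $(0,\sigma)$, to be chosen. On $\{\rho\ge-\epsilon\}$ put
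\[
\phi=\rho-\int_r^\sigma f(s)\,ds\ \text{ in the tube},\qquad
\phi=\rho\ \text{ elsewhere}.
\]
The constants below do not depend on $f$ or on small $\sigma$.

At a point of the tube with $r>0$, let $\nu=\nabla r$. Let $\mathcal T$ and $\xi_0\in\mathcal T$ be the parallel transports of $TM$ and $\xi$ from the nearest point of $M$. Let $\pi$ be the orthogonal projection onto $(\mathcal T\oplus\mathbb R\nu)^\perp$. Then
\[
J\mathcal T\perp\mathcal T,\qquad \xi=\xi_0+O(r),\qquad
\Hess r(v,v)=|\pi v|^2/r+O(|v|^2).
\]
The gradient $\nabla\phi=\xi+f\nu$ vanishes in the tube only at $q$. Indeed, near $q$ we have $\langle\xi,\nu\rangle>0$ for $r>0$, because $\Hess\rho$ is positive definite on $(T_qM)^\perp$. Away from $q$, the $\mathcal T$-component of $\xi$ is nonzero.

Let $v$ be a unit vector with $d\phi(v)=d\phi(Jv)=0$. Put
\[
a=\langle v,\nu\rangle,\quad b=\langle Jv,\nu\rangle,\quad
w=a^2+b^2\le1,\quad \kappa=|\pi v|^2+|\pi Jv|^2.
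\]
We have $\kappa+w\ge1$, since $J\mathcal T\perp\mathcal T$. Write $J\xi_0=\mu\nu+\pi J\xi_0$. The two conditions on $v$ give
\[
fa+\mu b=O(\sqrt\kappa+r),\qquad fb-\mu a=O(\sqrt\kappa+r).
\]
Squaring and adding these, and computing the Levi form, we find a constant $C_0$ with
\[
f^2w\le C_0(\kappa+r^2),\qquad
\mathcal L\phi(v)\ge1-C_0f+f'w+f\kappa/r.
\]
Use the first inequality on half of the term $f\kappa/r$. With $c_0=1/(2C_0)$ we get
\[
\mathcal L\phi(v)\ge1-(C_0+1)f+\frac{f\kappa}{2r}+\Big(f'+\frac{c_0f^3}{r}\Big)w.
\]
If $(C_0+1)f\ge\frac12$, then $\kappa+w\ge1$ and $f^2w\le C_0(\kappa+r^2)$ bound $\kappa$ below by a positive constant, for small $\sigma$. In that case $f\kappa/(2r)\ge(C_0+1)f$, again for small $\sigma$. Fix such a $\sigma$. In all cases,
\begin{equation}\label{eq:levi}
\mathcal L\phi(v)\ge\tfrac12+\big(f'+c_0f^3/r\big)w.
\end{equation}

To choose $f$, solve $f'=-\frac18-c_0f^3/(2r)$ backwards from $f(\sigma/2)=0$. Since $(f^{-2})'\ge c_0/r$, the solution tends to $+\infty$ at some $r_0>0$. Follow it until it reaches a large value, and continue it to the left by that constant. Extend it by $0$ to the right of $\sigma/2$. Multiply by a nondecreasing cutoff which vanishes near $0$ and equals $1$ for $r\ge r_0/2$, and smooth the two corners. This gives $f$ with
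\[
f'+c_0f^3/r\ge-\tfrac14,\qquad \int_0^\sigma f>\rho(q)+\epsilon.
\]

Thus $\phi(q)<-\epsilon$, and by \eqref{eq:levi} the regular level sets of $\phi$ are strongly pseudoconvex. For large $\lambda$, the function $e^{\lambda\phi}$ is therefore strongly plurisubharmonic on $\{\phi\ge-\epsilon/2\}$. Compose it with a convex nondecreasing function, so that the result $\tilde\rho$ is constant where $\phi\le-\epsilon/2$ and equals $e^{\lambda\phi}-1$ where $\phi\ge-\epsilon/4$. Since $\phi\le\rho$, we can extend $\tilde\rho$ by that constant to $\{\rho<-\epsilon\}$. Then $\tilde\rho$ is adapted, and has one critical point fewer in its positive set.

After finitely many repetitions, Lemma \ref{lem:push} applies. It gives an automorphism $\Psi_0$, close to the identity on $L$, such that the polynomially convex set $K=\Psi_0(A)$ misses $\Sigma$.

\medskip
\noindent\emph{Step 2: Separating the outer part of the section.}
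Let $\mu(z)$ now denote the Minkowski functional of $P$. Choose a small $\epsilon>0$ and an open neighborhood $V$ of $K\cup L$ such that
\begin{equation}\label{eq:shell}
V\cap\{1-2\epsilon\le\mu\le1+2\epsilon,\ |t|\le\epsilon\}=\emptyset.
\end{equation}
Put
\[
C=\{\mu\le1-2\epsilon\}\cap\Pi,\qquad
U=\{\mu<1+2\epsilon,\ |t|<\epsilon\},\qquad L'=L\cup\overline P.
\]
Then $L\cap\Pi\subset C$. By Lemma \ref{lem:ext}, $L'$ is polynomially convex and $\hull(K\cup C)\subset K\cup\Pi$. The compact set $\hull(K\cup C)\setminus(V\cup U)$ misses $L'$. Cover it by open balls $\beta_1,\dots,\beta_r\subset\C^{n+1}$, so small that for each $i$ some polynomial has negative real part on $L'$ and positive real part on $\overline\beta_i$.

We construct automorphisms $\Theta_0=\mathrm{id},\Theta_1,\dots,\Theta_r$, arbitrarily close to the identity on $L'$, such that
\begin{equation}\label{eq:hull}
\hull(K\cup\Theta_i(C))\subset V\cup U\cup\beta_{i+1}\cup\dots\cup\beta_r.
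\end{equation}
Given $\Theta_{i-1}$, the disjoint union $\Theta_{i-1}(L')\cup\overline\beta_i$ is polynomially convex by (H2). Shrink $\overline\beta_i$ within itself towards a point outside the hypersurface $\Theta_{i-1}(\Pi)$. Theorem \ref{th:AL} gives an automorphism $\chi$, close to the identity near $\Theta_{i-1}(L')$, with $\chi(\overline\beta_i)\cap\Theta_{i-1}(\Pi)=\emptyset$.

Put $\Theta_i=\chi^{-1}\circ\Theta_{i-1}$, so that $\Theta_i(\Pi)$ misses $\beta_i$. By (H1), the hull of $K\cup\Theta_i(C)$ still lies in $V\cup U\cup\beta_i\cup\dots\cup\beta_r$. By Lemma \ref{lem:ext}, it also lies in $K\cup\Theta_i(\Pi)$. Since $K\subset V$, \eqref{eq:hull} follows.

Write $\Theta=\Theta_r$ and $H=\hull(K\cup\Theta(C))\subset V\cup U$. Consider the relatively open subset $N=H\cap U\cap\{\mu>1-\epsilon\}$ of $H$. Its closure misses $\Theta(C)$. By \eqref{eq:shell} it also misses $V$, and hence lies in $U$. So the relative boundary of $N$ lies in $\{\mu=1-\epsilon\}$. As $\mu$ is convex, (H3) shows that $N$ is empty. In particular, $H\cap\Theta(\Sigma)=\emptyset$.

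Put $K'=\Theta^{-1}(K)$. We have proved that $\hull(K'\cup C)$ misses $\Sigma$. Moreover $K'\cap\overline P\subset C$, by \eqref{eq:shell} and because $\Theta$ is close to the identity on $\overline P$. Let $E=\hull((K'\cap\Pi)\setminus P)$. The set $\Sigma$ splits the polynomially convex set $\hull(K'\cup C)\cap\Pi$ into two compact parts. By (H2),
\begin{equation}\label{eq:CE}
K'\cap\Pi\subset C\cup E,\qquad C\cap E=\emptyset,\qquad
C\cup E\text{ is polynomially convex}.
\end{equation}

\medskip
\noindent\emph{Step 3: Moving $E$ into $P$.}
We find a path $a_\tau$ of affine automorphisms of $\C^n$, starting at the identity, such that $a_1(E)\subset P$ and every $C\cup a_\tau(E)$ is a polynomially convex disjoint union.

First use the dilations $z\mapsto\lambda z$, with $\lambda$ increasing from $1$. They are allowed by \eqref{eq:CE} and (H2), since $\lambda^{-1}C\subset C$.

Next, $\C^n\setminus E$ is connected. Take a path $\gamma$ in it from $0$ to a point outside a closed ball $\beta\supset E$. If $\lambda$ is large, then by (H2) and compactness all the sets $(\gamma(s)+\lambda^{-1}C)\cup E$ are polynomially convex disjoint unions, and $\gamma(1)+\lambda^{-1}C$ misses $\beta$. So we may continue with the maps $z\mapsto\lambda(z-\gamma(s))$.

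Now the image of $\beta$ is a ball disjoint from the convex set $C$. Shrink this ball and move it, within $\C^n\setminus C$, into $P\setminus C$. This is allowed by (H2). Reparametrize the whole path to make it smooth.

Define $\varphi_\tau$ to be the identity near $L\cup C$, and $(z,t)\mapsto(a_\tau(z),t)$ near $E$. Since $L\cap\Pi\subset C$, these maps are injective near $L\cup C\cup E$. By Lemma \ref{lem:ext}, the sets $L\cup C\cup a_\tau(E)$ are polynomially convex. Theorem \ref{th:AL} gives an automorphism $\Lambda$, close to the identity on $L$, with $\Lambda(\Pi)=\Pi$ and $\Lambda(C\cup E)\subset P$.

Finally, $\Psi=\Lambda\circ\Theta^{-1}\circ\Psi_0$ is close to the identity on the original set $L$, and
\[
\Psi(A)\cap\Pi=\Lambda(K'\cap\Pi)\subset P\subset D.
\]
This proves Lemma \ref{lem:main}, and with it Theorems \ref{th:embed} and \ref{th:section}. \qed

\section{Related results for other embeddings, domains, and sections}\label{sec:further}

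\subsection{Approximation by proper embeddings}
Forstneri\v c and Wold \cite{FW} showed that an embedding of a compact bordered Riemann surface into $\C^2$ can be approximated by proper embeddings of its interior. Here is a counterpart for hypersurfaces.

\begin{corollary}
Let $D\subset\C^n$ $(n\ge2)$ be a convex domain and $C\subset D$ be a compact convex set. Let $f$ be a holomorphic embedding of a neighborhood of $C$ into $\C^{n+1}$, with $f(C)$ polynomially convex. Then $f$ can be approximated on $C$ by proper holomorphic embeddings $D\to\C^{n+1}$.
\end{corollary}

\begin{proof}
The normal bundle of $f$ is trivial near $C$. So $f$ extends to an injective holomorphic map $F$ on a convex neighborhood of $C$ in $\C^{n+1}$. After affine changes, $0\in C$, $F(0)=0$, and $dF_0$ is the identity. The sets $F(\tau C)$ are polynomially convex, by the Oka--Weil theorem applied to $F^{-1}$ on $F(C)$. Theorem \ref{th:AL}, for the isotopy $\tau^{-1}F(\tau\,\cdot)$, gives an automorphism $\Theta$ close to $F$ near $C$. Take $\Psi$ from Theorem \ref{th:section}, close to the identity near $C$. Then $\Theta\circ\Psi^{-1}|_D$ is the required embedding.
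\end{proof}

\subsection{Nonconvex domains}
Lemma \ref{lem:main} is invariant under the maps $(z,t)\mapsto(\theta(z),t)$, where $\theta$ is an automorphism of $\C^n$. So the proof of Theorem \ref{th:section} applies whenever $D$ is an increasing union of images of convex domains under automorphisms of $\C^n$. One only has to take for $C$ the corresponding image of a compact convex set. All such domains therefore embed properly into $\C^{n+1}$. We do not know whether every pseudoconvex Runge domain does.

\subsection{Sections by lines}
Let $m\ge3$, $1\le k<m$, and let $D\subset\C^k$ be a convex domain. Applying Theorem \ref{th:section} to $D\times\C^{m-1-k}$ gives a Fatou--Bieberbach domain $\Omega\subset\C^m$ with $\Omega\cap\C^k=D$. In particular, the entire intersection of a Fatou--Bieberbach domain in $\C^m$ with a complex line can be a round disc. Our argument does not give this in $\C^2$, where an automorphism preserving a line acts affinely on it.

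\end{document}
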